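\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\Ge}{\mathcal{G}}
\newcommand{\Ka}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On the number of isosceles triangles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C10}

\begin{document}

\begin{abstract}
We prove that $n$ points in the Euclidean plane span
$$O\left(n^{\frac{17}{8}}\log^{\frac18}n\right)$$
isosceles triangles. This lowers the exponent $2.136\ldots$ obtained by Pach and Tardos in 2002 for a problem of Erd\H os and Purdy. The conjectured exponent $2$ is not reached.

Segments of a fixed length are represented by lines in the Klein image of a regular line complex, so that mirror images become intersecting lines. Rudnev's incidence theorem then limits how often perpendicular bisectors can repeat. We apply this separately in each cell of a polynomial partition, and gain because a line can serve as a bisector in only a few cells.

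More generally, if the apex is taken from a set of $m$ points and the base from a set of $n$ points, we obtain the bound $O(m^{\frac34}n^{\frac{11}{8}}\log^{\frac18}n+mn\log n+n^2)$. It is sharp up to a logarithmic factor for $m\leq n^{\frac56}$ and for $m\geq n^{\frac32}$.
\end{abstract}

\maketitle

\section{Introduction}

All point sets in this paper are finite, and $|X|$ is the number of elements of $X$. We write $U\ll V$ or $U=O(V)$ if $U\leq CV$ for an absolute constant $C$, and $V\gg U$ means the same. The \emph{bisector} of two distinct points is their perpendicular bisector. A \emph{curve} is a straight line or a circle of positive radius, so two distinct curves have at most two common points.

\medskip
For $A,P\subset\R^2$ let
\begin{equation}\label{defT}
T(A,P):=\left|\{(p,a,b)\in A\times P\times P:\ a\neq b,\ \|p-a\|=\|p-b\|\}\right|.
\end{equation}
Thus $T(P):=T(P,P)$ counts the isosceles triangles spanned by $P$, degenerate ones included, each at most six times. Erd\H os and Purdy \cite{EP} asked how large this number can be when $|P|=n$; see also \cite{BMP}, Chapter 6. The square grid has $\gg n^2\log n$ isosceles triangles, and the maximum is expected to be $n^{2+o(1)}$.

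The apex of an isosceles triangle lies on the bisector of its base. So $T(P)$ counts incidences between $P$ and its bisectors, and the difficulty is that one line may bisect many bases. Pach and Sharir \cite{PS} showed that
\begin{equation}\label{ps}
T(P)=O\left(n^{\frac73}\right).
\end{equation}
Pach and Tardos \cite{PT} improved this to
\begin{equation}\label{pt}
T(P)=O_\epsilon\left(n^{\frac{11e-3}{5e-1}+\epsilon}\right)=O\left(n^{2.137}\right),
\end{equation}
where $e$ is the base of the natural logarithm. Their proof builds on the work of Sz\'ekely \cite{Sz}, Solymosi and T\'oth \cite{SoT}, and Tardos \cite{Ta} on distinct distances, and controls repeated bisectors by entropy inequalities for sums of angles. The sharper inequality of Katz and Tardos \cite{KT} yields the distance exponent $0.8641\ldots$, which corresponds to $2.1358\ldots$ in \eqref{pt}. We know of no better bound for $T(P)$.

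Another way to measure repetition is the \emph{bisector energy}, introduced by Lund, Sheffer and de Zeeuw \cite{LSZ}. It is the number of pairs of bases with a common bisector. If every curve contains at most $M$ points of $P$, they bound it by
\begin{equation}\label{lsz}
O_\epsilon\left(M^{\frac25}n^{\frac{12}{5}+\epsilon}+Mn^2\right),
\end{equation}
and Lund and Petridis \cite{LP} bound it by
\begin{equation}\label{lp}
O\left(n^{\frac52}\log^{\frac12}n+Mn^2\right).
\end{equation}
The grid, where $M=\sqrt n$, has energy $\gg n^{\frac52}$. Even for $M\leq \sqrt n$, combining \eqref{lp} directly with the Szemer\'edi--Trotter theorem gives only the exponent $\frac{13}{6}$ for $T(P)$, which is worse than \eqref{pt}.

\medskip
We show that the energy does beat \eqref{pt} once it is localised, with no assumption on $P$. The geometry behind our energy estimate is that of Rudnev \cite{R}. He represents points and planes of $\Pro^3$ by the two rulings of the Klein quadric, and cuts the quadric by a generic hyperplane. Incidences become intersections of lines in a three-dimensional quadric, which an algebraic theorem of Guth and Katz can count. We need the outcome over the reals only.

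\begin{theorem}[Rudnev \cite{R}, Theorem 3]\label{rud}
Let $Q$ be a set of points and $\Pi$ a set of planes in the real projective space $\Pro^3$, with $|Q|\geq|\Pi|$. If at most $k$ planes of $\Pi$ pass through any one line, then there are $O(|Q|\sqrt{|\Pi|}+k|Q|)$ incidences between $Q$ and $\Pi$.
\end{theorem}

We also quote three results about the plane.

\begin{theorem}[Szemer\'edi--Trotter \cite{ST}]\label{szt}
For $t\geq2$, the number of lines containing at least $t$ out of $m$ given points is $O(m^2t^{-3}+mt^{-1})$.
\end{theorem}

\begin{theorem}[Guth--Katz \cite{GK}, Proposition 2.2 and Theorem 4.1]\label{gk}
Let $X$ be a set of $N\geq2$ points in $\R^2$.
\begin{itemize}
\item[(i)] If $\nu_\delta$ is the number of ordered pairs of points of $X$ at distance $\delta$, then $\sum_{\delta>0}\nu_\delta^2=O(N^3\log N)$.
\item[(ii)] For every integer $D\geq1$ there is a nonzero real polynomial $f$ of degree at most $D$, with zero set $Z$, such that each connected component of $\R^2\setminus Z$ contains $O(N/D^2)$ points of $X$.
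\end{itemize}
\end{theorem}

\section{Main results}

Our main estimate concerns rich circles with prescribed centres. For $A,P\subset \R^2$, let $E_r(A,P)$ be the number of incidences between $P$ and the circles that are centred at a point of $A$ and contain at least $r$ points of $P$.

\begin{theorem}\label{main}
Let $|A|=m$, $|P|=n\geq2$ and $r\geq12$. Then
\begin{equation}\label{mainest}
E_r(A,P)=O\left(\frac{m^{\frac23}n^{\frac32}\log^{\frac16}n}{r^{\frac43}}+\frac{mn}{r}+\frac{n^2}{r^2}+n\right).
\end{equation}
\end{theorem}

Summation over $r$ gives the bound for triangles.

\begin{theorem}\label{iso}
Let $|A|=m$ and $|P|=n\geq2$. Then
\begin{equation}\label{isoest}
T(A,P)=O\left(m^{\frac34}n^{\frac{11}{8}}\log^{\frac18}n+mn\log n+n^2\right).
\end{equation}
In particular, any $n$ points in the plane span $O\left(n^{\frac{17}{8}}\log^{\frac18}n\right)$ isosceles triangles.
\end{theorem}

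Section \ref{tight} shows that \eqref{isoest} determines the maximum of $T(A,P)$ up to a logarithmic factor when $m\leq n^{\frac56}$ or $m\geq n^{\frac32}$. For $m=n$ it improves \eqref{pt} but does not settle the question of Erd\H os and Purdy. Remark \ref{gap} identifies an estimate that would.

As a consequence, every set of $n$ points has a subset of $n^{\frac{7}{16}-o(1)}$ points with no isosceles triangle. The exponent that follows from \eqref{pt} is $0.431\ldots$, against $\frac7{16}=0.4375$.

\medskip
Here is a sketch of the argument for $A=P$, ignoring logarithms. Suppose that, seen from a typical point, $P$ lies on circles with $r$ points each. Then $T(P)$ is about $rn^2$.

Partition the plane by a polynomial of degree a little less than $r$, so that cells have $N\approx n/r^2$ points. Each circle has about $r$ pairs of points sharing a cell. This gives $n^2$ triangles standing on only $n^2/r^2$ bases, so a typical bisector carries $r^2$ apexes. By Theorem \ref{szt} there are at most $n^2/r^6$ such lines, and hence each bisects at least $r^4$ bases.

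The bisector of two points of a cell must enter that cell, and a line enters only $O(r)$ cells. So within a single cell a typical bisector is repeated at least $r^3$ times. On the other hand, the energy bound \emph{for that cell} allows only $\sqrt N$ repetitions. Therefore $r^3\ll\sqrt n/r$, that is $r\ll n^{\frac18}$.

Curves with more than $\sqrt N$ points in a cell can make the energy larger. We discard the bases that lie on such a curve. This costs little, since any other circle meets the curve at most twice.

\medskip
Several ingredients are due to others. Pairs of neighbouring points on circles about the apexes go back to Sz\'ekely \cite{Sz}. Restricting an energy to nearby points is in the spirit of Solymosi and Zahl \cite{SZ}. Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS} reduced the bisector energy to Theorem \ref{rud} by means of the Blaschke--Gr\"unwald kinematic mapping, and removed rich lines and circles, as Lund \cite{L} had also done. Our Lemma \ref{energy} is a variant of \eqref{lp} obtained along those lines, and we prove it in full. The new step is to use it cell by cell, together with the bound on the number of cells in which a line is a bisector.

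\section{Geometric set-up}

\subsection{Background}\label{back}
Let $\Omega$ be a non-degenerate skew-symmetric bilinear form on $\R^4$. Two points $q,q'\in\Pro^3$ are \emph{conjugate} if $\Omega(q,q')=0$. The points conjugate to $q$ form a plane $\pi(q)$, and the bijection $q\mapsto\pi(q)$ is called a null polarity.

Each line $\Lambda$ has a \emph{polar line} $\Lambda^\perp$, consisting of the points conjugate to every point of $\Lambda$. Distinct lines have distinct polars. The plane $\pi(q)$ contains $\Lambda$ if $q\in\Lambda^\perp$, and meets $\Lambda$ in a single point otherwise.

The lines with $\Lambda=\Lambda^\perp$ form a regular line complex. Its image in the Klein quadric $\Ka\subset\Pro^5$ is a smooth hyperplane section $\Ge$. The lines of the complex through a point $q$ form a pencil in $\pi(q)$, which is a line in $\Ge$. Two such lines in $\Ge$ meet exactly when the corresponding points are conjugate. It was observed in \cite{R} that intersections of lines in $\Ge$ can therefore be counted by Theorem \ref{rud}. We use this in the following form.

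\begin{lemma}\label{conj}
A set $S\subset\Pro^3$ with at most $k$ points on any line contains $O(|S|^{\frac32}+k|S|)$ conjugate pairs.
\end{lemma}

\begin{proof}
Apply Theorem \ref{rud} to $S$ and the planes $\pi(q)$, $q\in S$. Those passing through a line $\Lambda$ correspond to the points of $S\cap\Lambda^\perp$.
\end{proof}

\subsection{Mirror images are intersecting lines in a three-quadric}\label{mirror}
Identify the plane with $\C$ and fix $\delta>0$. In this subsection a \emph{segment} is an ordered pair $(a,c)$ with $|c-a|=\delta$, and $a$ is its \emph{initial point}. Write $c=a+\delta w^2$, where $|w|=1$ and $w$ is determined up to sign. Regard $\C^2$ as $\R^4$, and let
$$
q(a,c):=\R\cdot(w,\,a\bar w)\in\Pro^3 .
$$
The point $q(a,c)$ determines $w^2$ and $a$, so we may identify a segment with its image. Put
$$
\Omega\big((w,\zeta),(w',\zeta')\big):=\Re(\zeta\bar w')-\Re(\zeta'\bar w).
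$$
This real bilinear form is skew-symmetric and non-degenerate. On the vectors representing two segments with initial points $a$ and $b$ it takes the value
\begin{equation}\label{form}
\Omega\big((w,a\bar w),(w',b\bar w')\big)=\Re\big((a-b)\,\overline{ww'}\big).
\end{equation}

\begin{lemma}\label{refl}
If the reflection in a line maps one segment to another, then the two segments are conjugate.
\end{lemma}

\begin{proof}
Let the axis have unit direction $v$. The linear part of the reflection is $z\mapsto v^2\bar z$. Hence $w'^2=v^2\bar w^2$, so $v=\pm ww'$. The vector $a-b$ is orthogonal to $v$, so \eqref{form} vanishes.
\end{proof}

Next we interpret collinearity in $\Pro^3$ in terms of the plane.

\begin{lemma}\label{lines}
Let $\Lambda\subset\Pro^3$ be a line containing a segment. Then one of the following holds.
\begin{itemize}
\item[(a)] All segments in $\Lambda\cup\Lambda^\perp$ have the same initial point.
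\item[(b)] The initial points of all segments in $\Lambda\cup\Lambda^\perp$ lie on one curve. Distinct segments in $\Lambda$ have distinct initial points, and so do distinct segments in $\Lambda^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V\subset\C^2$ be the real two-dimensional subspace defining $\Lambda$.

Suppose first that $V$ projects isomorphically onto the coordinate $w$. Then $V$ is given by $\zeta=\alpha w+\beta\bar w$ for some $\alpha,\beta\in\C$. Substitution into $\Omega$ shows that $V^\perp$ is given by $\zeta=\bar\alpha w+\beta\bar w$. The initial points are thus $\beta+\alpha w^2$ on $\Lambda$ and $\beta+\bar\alpha w^2$ on $\Lambda^\perp$. If $\alpha=0$ we have (a). Otherwise the initial point determines $w^2$, and we have (b) for the circle with centre $\beta$ and radius $|\alpha|$.

In the remaining case $V$ is spanned by a vector $(0,\eta)$ with $|\eta|=1$ and a vector $(w_0,a_0\bar w_0)$ representing a segment. All segments in $\Lambda$ have direction $w_0^2$, and their initial points lie on the line $a_0+\R\,\eta w_0$. Let $(w',b\bar w')$ represent a segment in $\Lambda^\perp$. Orthogonality to $(0,\eta)$ gives $w'=\pm i\eta$. By \eqref{form}, $b-a_0$ is then orthogonal to $i\eta w_0$, so $b$ lies on the same line. The direction is fixed on each of $\Lambda$ and $\Lambda^\perp$, which gives (b).
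\end{proof}

\subsection{The bisector energy off the rich curves}\label{rich}
Let $X\subset\R^2$ have $N$ points and let $s\geq1$. As long as some curve contains more than $s$ of the remaining points, remove all the remaining points on that curve. This produces a partition
$$
X=X_0\sqcup X_1\sqcup\ldots\sqcup X_h,\qquad h\leq N/s.
$$
For $i\geq1$ the part $X_i$ lies on a curve $\Gamma_i$, and these curves are distinct. No curve contains more than $s$ points of $X_0$. We fix one such partition and call it an \emph{$s$-splitting} of $X$.

An ordered pair of distinct points of $X$ is \emph{good} unless both belong to the same part $X_i$ with $i\geq1$. For a line $\ell$, let $K_X(\ell)$ be the number of good pairs with bisector $\ell$. One point of such a pair determines the other, so $K_X(\ell)\leq N$.

\begin{lemma}\label{energy}
For any $s$-splitting of a set $X$ of $N\geq2$ points,
\begin{equation}\label{enest}
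\sum_\ell K_X(\ell)^2\ll N^{\frac52}\log^{\frac12}N+\left(s+\frac Ns\right)N^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $M=s+2N/s$. For a curve $\Gamma$, let $\Gamma^*=(\Gamma\cap X)\setminus X_i$ if $\Gamma=\Gamma_i$ for some $i$, and $\Gamma^*=\Gamma\cap X$ otherwise. The set $\Gamma^*$ has at most $s$ points in $X_0$ and at most two in each other part. Hence
\begin{equation}\label{star}
|\Gamma^*|\leq M,\quad\text{and every good pair on $\Gamma$ has a member in $\Gamma^*$.}
\end{equation}

The left-hand side of \eqref{enest} counts good pairs $(a,b)$, $(c,d)$ with a common bisector. If $a=c$ then $b=d$, which accounts for at most $N^2$ quadruples. Otherwise $(a,c)$ and $(b,d)$ are segments of the same length $\delta>0$, and they are conjugate by Lemma \ref{refl}.

Fix $\delta$. Let $S\subset\Pro^3$ be the set of segments of length $\delta$ with both ends in $X$, and let $\nu=|S|$. We claim that the number of conjugate pairs in $S$ whose initial points form a good pair is
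\begin{equation}\label{claim}
O\left(\nu^{\frac32}+M\nu\right).
\end{equation}

Removing rich lines one at a time, write $S=S_0\sqcup S_1\sqcup\ldots\sqcup S_g$ with $g\leq\sqrt\nu$. Here $S_1,\ldots,S_g$ lie on distinct lines $\Lambda_1,\ldots,\Lambda_g$ and have more than $\sqrt\nu$ points each, while $S_0$ has at most $\sqrt\nu$ points on any line. By Lemma \ref{conj} there are $O(\nu^{\frac32})$ conjugate pairs within $S_0$. By symmetry it remains to count pairs $(q,q')$ with $q\in S_j$ for some $j\geq1$.

If $q'\notin\Lambda_j^\perp$, then $q'$ is conjugate to at most one point of $S_j$. Such pairs number at most $g\nu\leq\nu^{\frac32}$ in all.

For $q'\in\Lambda_j^\perp$ apply Lemma \ref{lines} to $\Lambda_j$. In case (a) the initial points coincide, so they do not form a good pair. In case (b) they lie on a curve $\Gamma$. By \eqref{star} one of them is in $\Gamma^*$, and this leaves at most $M$ choices for the corresponding segment. So there are at most $M(|S_j|+|S\cap\Lambda_j^\perp|)$ pairs for each $j$. The lines $\Lambda_j^\perp$ are distinct, so
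$$\sum_j|S\cap\Lambda_j^\perp|\leq\nu+\binom g2\leq2\nu .$$
This proves \eqref{claim}.

Now sum \eqref{claim} over $\delta$. We have $\sum_\delta\nu_\delta\leq N^2$. By the Cauchy--Schwarz inequality and Theorem \ref{gk}(i),
$$
\sum_\delta\nu_\delta^{\frac32}\leq\Big(\sum_\delta\nu_\delta\Big)^{\frac12}\Big(\sum_\delta\nu_\delta^2\Big)^{\frac12}\ll N^{\frac52}\log^{\frac12}N .
$$
This gives \eqref{enest}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We repeatedly use that $h$ distinct curves have at most
\begin{equation}\label{triv}
n+h(h-1)
\end{equation}
incidences with $n$ points. Indeed, a point on $j\geq1$ of the curves contributes $j\leq1+\binom j2$, and each pair of curves shares at most two points.

Let $\mathcal C$ be the set of circles counted in $E_r=E_r(A,P)$. Suppose first that $r>12\sqrt n$. Then $\lceil\sqrt n\,\rceil$ circles from $\mathcal C$ would have more than $12n$ incidences, contrary to \eqref{triv}. So $|\mathcal C|\leq\sqrt n$, and $E_r\leq2n$. From now on $12\leq r\leq12\sqrt n$. Put
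$$
D=\left\lfloor\frac r{12}\right\rfloor,\qquad s=\frac{\sqrt n}{D}\geq1,\qquad \lambda=\log n .
$$

\subsection{Triangles with the base in one cell}
Apply Theorem \ref{gk}(ii) to $P$ with degree $D$. The components $\tau$ of $\R^2\setminus Z$ are called cells. The sets $P_\tau=P\cap\tau$ satisfy
$$|P_\tau|\ll s^2,\qquad \sum_\tau|P_\tau|\leq n .$$
Fix an $s$-splitting of each $P_\tau$. A \emph{good base} is a good pair in one of these splittings. Write $K_\tau(\ell)=K_{P_\tau}(\ell)$ and $k(\ell)=|A\cap\ell|$. Then
$$
F:=\sum_{\ell,\tau}k(\ell)K_\tau(\ell)
$$
is the number of triples $(p,a,b)$ in \eqref{defT} for which $(a,b)$ is a good base. We first show that
\begin{equation}\label{lower}
E_r\ll F+n .
\end{equation}

At most $D/2\leq\sqrt n$ circles are contained in $Z$. By \eqref{triv} they contribute $O(n)$ to $E_r$.

Let $\gamma\in\mathcal C$ be any other circle. It meets $Z$ in at most $2D$ points, so it meets at most $2D$ cells. Discard the points of $P\cap\gamma$ on $Z$. Discard also the points of every part, in any of the splittings, whose curve is $\gamma$ itself, and let $y_\gamma$ be their number. Each part has only one curve, so $\sum_\gamma y_\gamma\leq n$.

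Suppose that $x$ points of $\gamma$ remain in a given cell. At most two of them belong to any one part with positive index. So they form at least $x(x-2)\geq x-2$ good bases. Summing over the cells met by $\gamma$, we find that $\gamma$ carries at least
$$
|P\cap\gamma|-2D-y_\gamma-4D\ \geq\ \tfrac12|P\cap\gamma|-y_\gamma
$$
good bases, since $|P\cap\gamma|\geq12D$. Together with the centre of $\gamma$, each of them is a triple counted by $F$, and different circles give different triples. This proves \eqref{lower}.

\subsection{Three bounds on the bisectors}
Counting all pairs that share a cell gives
\begin{equation}\label{one}
\sum_{\ell,\tau}K_\tau(\ell)\leq\sum_\tau|P_\tau|^2\ll ns^2=\frac{n^2}{D^2}.
\end{equation}

Since $|P_\tau|\ll s^2$, Lemma \ref{energy} gives $\sum_\ell K_\tau(\ell)^2\ll\lambda^{\frac12}s|P_\tau|^2$ for each cell. Hence
\begin{equation}\label{two}
\sum_{\ell,\tau}K_\tau(\ell)^2\ll\lambda^{\frac12}ns^3=\frac{\lambda^{\frac12}n^{\frac52}}{D^3}.
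\end{equation}

Finally, suppose that $K_\tau(\ell)>0$. Then $\ell$ separates two points of the connected set $\tau$, so it meets $\tau$. In particular $\ell\not\subset Z$, so $\ell$ meets $Z$ in at most $D$ points and meets at most $D+1$ cells. Therefore
\begin{equation}\label{three}
|\{\tau:\ K_\tau(\ell)>0\}|\leq D+1\qquad\text{for every line }\ell .
\end{equation}

\subsection{Summation over the bisectors}
We split $F$ according to the size of $k(\ell)$. By \eqref{one}, the lines with $k(\ell)\leq1$ contribute $O(n^2/D^2)$.

By Theorem \ref{szt} there are $O(\sqrt m)$ lines with $k(\ell)>\sqrt m$, and by \eqref{triv} their values $k(\ell)$ add up to $O(m)$. By \eqref{three}, every line satisfies $\sum_\tau K_\tau(\ell)\ll Ds^2=n/D$. So these lines contribute $O(mn/D)$.

For a power of two $t$ with $2\leq t\leq\sqrt m$, let
$$
B_t=\sum_{\ell:\ t\leq k(\ell)<2t}\ \sum_\tau K_\tau(\ell).
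$$
By Theorem \ref{szt} and \eqref{three}, this sum has $O(Dm^2/t^3)$ nonzero terms. The Cauchy--Schwarz inequality and \eqref{two} give
$$
B_t\ll\left(\frac{Dm^2}{t^3}\right)^{\frac12}\left(\frac{\lambda^{\frac12}n^{\frac52}}{D^3}\right)^{\frac12}=\frac{mn^{\frac54}\lambda^{\frac14}}{Dt^{\frac32}} .
$$
Also $B_t\ll n^2/D^2$ by \eqref{one}. For $U,V>0$, summing two geometric series shows that
$$\sum_{t=2^j}\min\left(Ut,\,Vt^{-\frac12}\right)\ll U^{\frac13}V^{\frac23}.$$
The remaining lines thus contribute at most
$$
\sum_t2tB_t\ll\left(\frac{n^2}{D^2}\right)^{\frac13}\left(\frac{mn^{\frac54}\lambda^{\frac14}}{D}\right)^{\frac23}=\frac{m^{\frac23}n^{\frac32}\lambda^{\frac16}}{D^{\frac43}} .
$$
Adding the three contributions and using \eqref{lower} and $D\gg r$, we obtain \eqref{mainest}. \qed

\section{Applications of Theorem \ref{main}}

\subsection{On isosceles triangles}

\begin{proof}[Proof of Theorem \ref{iso}]
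A circle centred in $A$ with $x$ points of $P$ accounts for $x(x-1)$ triples in \eqref{defT}. Also $E_r\leq mn$ for every $r$, since a centre and a point determine the circle. Hence
$$
T(A,P)\ll mn+\sum_r rE_r ,
$$
where $r$ runs over the powers of two with $16\leq r\leq n$.

After multiplication by $r$, the last three terms of \eqref{mainest} sum to $O(mn\log n+n^2)$. We replace the first term by $mn$ whenever that is smaller. Its total contribution is then
$$
\sum_r\min\left(mnr,\ m^{\frac23}n^{\frac32}\lambda^{\frac16}r^{-\frac13}\right)\ll(mn)^{\frac14}\left(m^{\frac23}n^{\frac32}\lambda^{\frac16}\right)^{\frac34}=m^{\frac34}n^{\frac{11}{8}}\lambda^{\frac18},
$$
where again $\lambda=\log n$. This proves \eqref{isoest}. Taking $A=P$ gives the last statement.
\end{proof}

\subsection{Tightness of Theorems \ref{main} and \ref{iso}}\label{tight}
If $P$ lies on a circle centred at a point of $A$, then $T(A,P)\geq n(n-1)$. If $A$ lies on a line and $P$ consists of pairs of distinct points symmetric in that line, then $T(A,P)\geq mn$. On the other hand, $m^{\frac34}n^{\frac{11}{8}}\leq n^2$ for $m\leq n^{\frac56}$, and $m^{\frac34}n^{\frac{11}{8}}\leq mn$ for $m\geq n^{\frac32}$. So in both ranges \eqref{isoest} is sharp up to a factor $\log n$.

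The term $n^2/r^2$ in \eqref{mainest} is attained by a version of Elekes's circle grid \cite{E}. With $i,x,y$ integers, take $A=\{(i,0):1\leq i\leq m\}$ and
$$
P=\left\{\left(x,\sqrt{y-x^2}\right):\ 1\leq x\leq r,\ \ r^2<y\leq r^2+4rm\right\},
$$
so that $n=4r^2m$. The squared distances between $A$ and $P$ are $i^2+y-2ix$. For each $i$ and each integer $v\in(r^2,r^2+2rm]$, the $r$ points with $y=v+2ix$ lie on one circle centred at $(i,0)$. Hence $E_r\geq2r^2m^2=n^2/(8r^2)$.

We do not expect the first term of \eqref{mainest} to be sharp.

\begin{remark}\label{gap}
The energy bound \eqref{enest} is sharp for the grid up to the logarithm, but there the energy comes from very few lines. Our argument allows a \emph{typical} bisector in a cell to be repeated $\sqrt N$ times, and this is where it seems to lose.

Suppose one knew that $\sum_\ell K_X(\ell)^{\frac32}=O_\epsilon(N^{2+\epsilon})$ for $s$-splittings of sets of size $N\ll s^2$, with $N^{2+\epsilon}$ replaced by $Ns^{2+2\epsilon}$ when $N<s^2$. H\"older's inequality, \eqref{three} and Theorem \ref{szt} would then bound the contribution to $F$ of the lines with $2\leq k(\ell)\leq\sqrt m$ by
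$$
O_\epsilon\left((Dm^2\log m)^{\frac13}\left(\frac{n^{2+\epsilon}}{D^2}\right)^{\frac23}\right).
$$
For $m=n$ this is $O_\epsilon(n^{2+\epsilon}/r)$, which would give $T(P)\leq n^{2+o(1)}$. We have not been able to prove such an estimate.
\end{remark}

\subsection{On repeated distances in subsets}

\begin{corollary}
Let $P$ be a set of $n\geq2$ points in the plane.
\begin{itemize}
\item[(i)] $P$ has a subset of size $\gg n^{\frac7{16}}\log^{-\frac1{16}}n$ that spans no isosceles triangle, degenerate or not.
\item[(ii)] The number of four-point subsets of $P$ whose six distances are not all distinct is $O(n^{\frac{25}{8}}\log^{\frac18}n)$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{iso}, $T(P)\leq T_0:=Cn^{\frac{17}{8}}\log^{\frac18}n$, where we may take $C\geq1$.

For (i), keep each point independently with probability $\rho=\frac12\sqrt{n/T_0}$, and then delete one vertex of each surviving isosceles triangle. The expected number of points left is at least $\rho n-\rho^3T_0=\frac34\rho n$.

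For (ii), two equal distances in a four-point set either share an endpoint or do not. The first case occurs for at most $nT_0$ subsets. The second occurs for $O(n^3\log n)$ subsets, by Theorem \ref{gk}(i).
\end{proof}

\end{document}
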